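\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[$L^p$ resolvent estimates at minimal regularity]{On $L^p$ resolvent estimates for Laplace--Beltrami operators of minimal regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the least H\"older regularity of the metric under which the uniform resolvent estimate of Dos Santos Ferreira, Kenig and Salo holds on compact manifolds of dimension $n\geq3$. It is $C^s$ with $s=\max(1,2-4/n)$, the threshold being included. The estimate was previously known for $C^{1,1}$ metrics. Our proof regularizes the operator at a scale which depends on the amplitude of the solution. It also gives the sharp spectral cluster bounds for $C^s$ metrics, $1\leq s<2$, in all dimensions and for all exponents, apart from a single exponent when $s=1$ and $n\geq7$.
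\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The purpose of this article is to find how much smoothness of the metric is needed in the uniform resolvent estimate of Dos Santos Ferreira, Kenig and Salo \cite{DKS}. That estimate carries over to compact manifolds the inequalities of Kenig, Ruiz and Sogge \cite{KRS} in Euclidean space and of Shen \cite{Shen} on the torus. It was proved for smooth metrics, by means of Hadamard's parametrix.

Let $M$ be a smooth compact manifold of dimension $n$ without boundary, and let $g$ be a metric of class $C^s$. This means H\"older continuous if $0<s<1$, Lipschitz if $s=1$, and $C^{1,s-1}$ if $1<s\leq2$. The operator $\Delta_g$ is defined by its Dirichlet form. We set
\[
R(z)=(-\Delta_g+z)^{-1},\qquad \Xi_\delta=\{z\in\C\setminus\R_-:\re\sqrt z\geq\delta\},
\]
where $\delta>0$ and $\sqrt z$ is the principal branch. The theorem of \cite{DKS} states that if $g$ is smooth and $n\geq3$, then
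\begin{equation}\label{main}
\|u\|_{L^{\frac{2n}{n-2}}(M)}\leq C\|(\Delta_g-z)u\|_{L^{\frac{2n}{n+2}}(M)},\qquad z\in\Xi_\delta .
\end{equation}

Bourgain, Shao, Sogge and Yao \cite{BSSY} showed that the shape of the region $\Xi_\delta$ is optimal on Zoll manifolds. Larger regions are allowed in nonpositive curvature and on tori \cite{BSSY,Hi}, and other exponents were treated in \cite{BDK,FS}. As for regularity, \eqref{main} holds for $C^{1,1}$ metrics by work of Koch and Tataru \cite{KT}, Smith \cite{Sm1} and Cuenin \cite{Cu}, and for metrics of bounded sectional curvature by Smith \cite{Sm3}. For general $C^s$ metrics with $s<2$, Cuenin \cite{Cu} obtained it in the smaller region $\re\sqrt z\gtrsim|z|^{(2-s)/(4+2s)}$, and asked for the minimal regularity under which it holds in $\Xi_\delta$. Our main result answers this question.

\begin{thm}\label{T1}
Let $n\geq3$ and $s_n=\max(1,2-4/n)$.
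\begin{enumerate}
\item[(i)] If $g$ is of class $C^{s_n}$ and $\delta>0$, there is a constant $C$ such that \eqref{main} holds for all $z\in\Xi_\delta$ and all $u$ in the domain of $\Delta_g$, in particular for $u\in C^\infty(M)$.
\item[(ii)] If $0<s<s_n$, then $M$ carries a $C^s$ metric for which this conclusion fails for every $\delta>0$.
\end{enumerate}
\end{thm}

Thus Lipschitz metrics suffice exactly in dimensions three and four.

The obstacle to such a result was the lack of sharp bounds on the spectral projector $\Pi_\lambda$ of $\sqrt{-\Delta_g}$ associated with $[\lambda,\lambda+1]$. For $1\leq s<2$ put
\[
q_s=\frac{2(n+2/s)}{n-1},\qquad
\sigma_s(q)=\begin{cases}\frac{2(n-1)}{2+s}\big(\frac12-\frac1q\big),&2\leq q\leq q_s,\\[3pt]
n\big(\frac12-\frac1q\big)-\frac12,&q_s\leq q\leq\infty .\end{cases}
\]
The second expression is Sogge's exponent \cite{Sog} for smooth metrics, and $\sigma_s(q)$ is the larger of the two. The examples of Smith and Sogge \cite{SS} and of Smith and Tataru \cite{ST} show that no bound on $\|\Pi_\lambda\|_{L^2\to L^q}$ better than $\lambda^{\sigma_s(q)}$ holds for all $C^s$ metrics. Smith \cite{Sm2} proved this bound for $q\leq 2(n+1)/(n-1)$ and for $q=\infty$.

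For Lipschitz metrics, Koch, Smith and Tataru \cite{KST3} proved it when $n=2$, with a logarithmic loss for $6<q\leq8$, and when $n\geq3$ and $q>(6n-2)/(n-1)$. The latter range never contains $2n/(n-2)$. The bound for all $q\geq q_1$ is stated as a conjecture in \cite{Cu}; see \cite{CNS} for a recent account. We call $q$ \emph{exceptional} if $s=1$, $n\geq7$ and $q=q_1$.

\begin{thm}\label{T2}
Let $n\geq2$, let $g$ be of class $C^s$ with $1\leq s<2$, and let $2\leq q\leq\infty$ be nonexceptional. Then
\begin{equation}\label{cluster}
\|\Pi_\lambda\|_{L^2(M)\to L^q(M)}\leq C\lambda^{\sigma_s(q)},\qquad\lambda\geq1 .
\end{equation}
If moreover $2<q<\infty$ and $n(1-2/q)\leq2$, then for every $\delta>0$
\begin{equation}\label{resolvent}
\|R(z)\|_{L^{q'}(M)\to L^q(M)}\leq C|z|^{\sigma_s(q)-\frac12},\qquad z\in\Xi_\delta .
\end{equation}
\end{thm}

We have $2n/(n-2)\geq q_s$ exactly when $s\geq2-4/n$, and then $\sigma_s(2n/(n-2))=1/2$. Since $s_n>1$ for $n\geq5$, Theorem \ref{T1}(i) is a special case of \eqref{resolvent}.

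The proof begins, as in \cite{KT,KTZ}, by regarding one space variable as time. Let $h$ be the wavelength. During a time $\omega^{2/s-1}$, the metric can separate nearby rays by an angle of about $\omega$, and it may be smoothed at the scale $h/\omega$. For $s=1$ and $n=2$ these scales were used by Koch, Smith and Tataru \cite{KST2}, who were inspired by Geba and Tataru \cite{GT}.

Our main new step is to tie $\omega$ to the \emph{amplitude} of the solution. We prove a pointwise bound on the kernel of the smoothed propagator, and use it only on the set where the solution exceeds $(\omega/h)^{(n-1)/2}$. The splitting of $TT^*$ on a level set into near and far parts goes back to Bourgain \cite{Bo}. This gives a weak type estimate at $q_s$, hence the result for $q\neq q_s$. To reach $q_s$ itself we must sum over all amplitudes. For this we combine a broad--narrow decomposition in the manner of \cite{BG}, an interaction Morawetz inequality in the manner of \cite{CKSTT}, and a counting argument.

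\begin{rem}
We do not prove \eqref{cluster} at the exceptional exponent, and we leave that case open. The restriction comes only from Lemma \ref{leak} and does not affect Theorem \ref{T1}.
\end{rem}

We write $A\lesssim B$ if $A\leq CB$ with $C$ independent of the frequency and of the scales introduced below, and $A\simeq B$ if also $B\lesssim A$. An unmarked norm is an $L^2$ norm.

Section 2 reviews the semiclassical calculus. In Section 3 we bound the kernel of the regularized propagator, and in Section 4 we deduce space-time estimates. Section 5 returns to the manifold and proves Theorem \ref{T2}. The last section contains the counterexamples.

\section{Semiclassical operators}

We collect the facts on pseudodifferential operators which are used later. Let $0<h\leq1$ and $D=-i\pa$. We denote by $a(x,hD)$ and $a^w$ the standard and the Weyl semiclassical quantizations of a symbol $a$ on $\R^d\times\R^d$. One has
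\begin{equation}\label{exact}
[x_j,a^w]=ih(\pa_{\xi_j}a)^w,\qquad [hD_j,a^w]=-ih(\pa_{x_j}a)^w .
\end{equation}

\subsection{Rough symbols}
Suppose that $a$ is supported in a fixed ball in $\xi$ and that all $\pa_\xi^\alpha a$ are bounded. The kernel of $a^w$ is $h^{-d}\check a(\frac{x+y}2,\frac{x-y}h)$, where the partial inverse Fourier transform $\check a$ decays rapidly in its second argument. The kernel of $a(x,hD)$ is $h^{-d}\check a(x,\frac{x-y}h)$. Schur's test gives the following.
\begin{enumerate}
\item[(R1)] Both operators are bounded on every $L^p$, with norm at most $C\max_{|\alpha|\leq d+2}\|\pa_\xi^\alpha a\|_{L^\infty}$.
\item[(R2)] If the $\pa^\alpha_\xi a$ and $\phi(x)$ are Lipschitz in $x$, then $a^w-a(x,hD)$ and $a(x,hD)\phi-(a\phi)(x,hD)$ are $O(h)$ on $L^2$.
\item[(R3)] If $|\pa_\xi^\alpha a(x,\xi)-\pa_\xi^\alpha a(x_0,\xi)|\lesssim|x-x_0|^\theta$ for all $\alpha$, with $0\leq\theta\leq1$, then
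\[
\|(a^w-a(x_0,\xi_0))f\|\lesssim\||x-x_0|^\theta f\|+h^\theta\|f\|+\||hD-\xi_0|f\| .
\]
\end{enumerate}
For (R3), apply Schur's test to $a^w-a(x_0,hD)$ and Plancherel's theorem to $a(x_0,hD)-a(x_0,\xi_0)$.

\subsection{Smooth symbols}
When $l\omega\geq h$, let $S(l,\omega)$ be the class of symbols such that $|\pa_x^\beta\pa_\xi^\alpha a|\leq C_{\alpha\beta}l^{-|\beta|}\omega^{-|\alpha|}$. A dilation turns it into the usual class $S(1)$ with semiclassical parameter $h'=h/(l\omega)$. The following standard statements \cite[Chapter 4]{Zw} hold on $L^2$, uniformly for symbols in bounded subsets of $S(l,\omega)$.
\begin{enumerate}
\item[(S1)] $a^w$ is bounded. Averaging over signs, we get $\sum\|a_i^wf\|^2\lesssim\|f\|^2$ whenever the sums $\sum\pm a_i$ are bounded in $S(l,\omega)$.
\item[(S2)] $a_1^wa_2^w=(a_1a_2)^w+O(h')$. If the supports are disjoint, the product is $O(h'^N)$ for every $N$.
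\item[(S3)] With $\{a_1,a_2\}=\pa_\xi a_1\cdot\pa_xa_2-\pa_xa_1\cdot\pa_\xi a_2$ and a suitable seminorm $|\cdot|_S$ of $S(l,\omega)$,
\[
\Big\|\frac ih[a_1^w,a_2^w]-\{a_1,a_2\}^w\Big\|\lesssim h\sum_{|\alpha|+|\beta|=2}|\pa_x^\beta\pa_\xi^\alpha a_1|_S\,|\pa_x^\alpha\pa_\xi^\beta a_2|_S .
\]
\item[(S4)] If $a\geq0$, then $a^w\geq-Ch'$ (the sharp G\aa rding inequality).
\end{enumerate}
Statement (S3) is Taylor's formula with integral remainder in the composition formula, followed by (S1).

\section{The regularized propagator}

Let $d=n-1\geq1$ and $1\leq s<2$. In this section and the next, $b(t,x,\xi)$ is a real symbol on $\R\times\R^d\times\R^d$, supported in a fixed ball in $\xi$. We assume that each $\pa_\xi^\alpha b$ is bounded in $C^s_{t,x}$, uniformly in $\xi$, and that for some $c_0>0$
\begin{equation}\label{convex}
\pa_\xi^2b\geq c_0\,\mathrm{Id}\quad\text{when }|\xi|\leq4 .
\end{equation}
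For $0<r\leq1$, let $b_r$ be the convolution of $b$ in $x$ with an even nonnegative mollifier at the scale $r$. It satisfies the same assumptions uniformly in $r$, and for $|\beta|\geq2$
\begin{equation}\label{moll}
|\pa_\xi^\alpha(b-b_r)|\lesssim r^s,\quad|\pa_x\pa_\xi^\alpha(b-b_r)|\lesssim r^{s-1},\quad|\pa_x^\beta\pa_\xi^\alpha b_r|\lesssim r^{s-|\beta|}.
\end{equation}
We put $\cL=\pa_t+\frac ihb^w$ and $\cL_r=\pa_t+\frac ihb_r^w$. Their unitary propagators are $U(t,t')$ and $U_r(t,t')$.

To an angle $\omega>0$ we attach a time, a length, an amplitude and a semiclassical parameter:
\[
T_\omega=\omega^{2/s-1},\qquad\ell_\omega=\omega T_\omega,\qquad A_\omega=(\omega/h)^{d/2},\qquad\hbar_\omega=\frac h{\omega\ell_\omega}.
\]
Then $\hbar_\omega\leq1$ if and only if $\omega\geq\omega_0:=h^{s/(s+2)}$, and
\begin{equation}\label{scales}
\ell_\omega^{s-1}=\omega/T_\omega,\qquad h^{-1}(h/\omega)^s=\hbar_\omega^{s-1}/T_\omega .
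\end{equation}

\subsection{Bicharacteristics}
We give phase space the doubling metric
\[
\dist((x,\xi),(x',\xi'))=\max(|x-x'|^{s/2},|\xi-\xi'|).
\]
Its balls of radius $\omega$ are the products $B(x,\ell_\omega)\times B(\xi,\omega)$. The bicharacteristics of $b_r$ are the solutions of $\dot x=\pa_\xi b_r$, $\dot\xi=-\pa_xb_r$.

\begin{lemma}\label{flow}
Let $0<\omega\leq10$, and let $(X,Y)$ be the difference of two bicharacteristics of $b_r$ which are at distance at most $\omega$ at time $t'$. If $\eps$ is small enough and $|t-t'|\leq\eps T_\omega$, then, uniformly in $r$,
\[
|X(t)-X(t')|\lesssim\eps\ell_\omega,\qquad|Y(t)-Y(t')|\lesssim\eps\omega .
\]
\end{lemma}

\begin{proof}
As long as $|X|\leq2\ell_\omega$ and $|Y|\leq2\omega$, we have $|\dot X|\lesssim|X|+|Y|\lesssim\ell_\omega/T_\omega$. By \eqref{scales} we also have $|\dot Y|\lesssim|X|^{s-1}+|Y|\lesssim\omega/T_\omega$. A continuity argument gives the claim.
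\end{proof}

\subsection{Kernel bounds}

\begin{prop}\label{kernel}
Let $\chi\in C_0^\infty(B(0,2))$. There is $c\in(0,1)$ such that, if $\omega_0\leq\omega\leq1$, $r=h/\omega$ and $h\omega^{-2}\leq|t-t'|\leq cT_\omega$, then
\[
\|U_r(t,t')\chi(hD)\|_{L^1\to L^\infty}\lesssim A_\omega^2 .
\]
\end{prop}

\begin{proof}
Put $T=|t-t'|$ and $\ell=\omega T$, so that $h\leq\ell\omega$ and $\ell\leq\ell_\omega$.

We first propagate moments. Given a bicharacteristic $(x(\tau),\xi(\tau))$ of $b_r$, set
\[
Z_j=\ell^{-1}(x_j-x_j(\tau)),\qquad Z_{d+j}=\omega^{-1}(hD_j-\xi_j(\tau)),\qquad1\leq j\leq d .
\]
Let $\|f\|_{N,\tau}$ be the sum of the norms $\|Z_{i_1}\cdots Z_{i_k}f\|$ over $0\leq k\leq N$ and all indices. We claim that
\begin{equation}\label{moments}
\|U_r(t,t')f\|_{N,t}\leq C_N\|f\|_{N,t'} .
\end{equation}
By \eqref{exact} and Hamilton's equations,
\begin{align*}
[\cL_r,Z_j]&=\ell^{-1}\big((\pa_{\xi_j}b_r)^w-\pa_{\xi_j}b_r(\tau,x(\tau),\xi(\tau))\big),\\
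[\cL_r,Z_{d+j}]&=-\omega^{-1}\big((\pa_{x_j}b_r)^w-\pa_{x_j}b_r(\tau,x(\tau),\xi(\tau))\big).
\end{align*}
Apply (R3) with $\theta=1$ and $\theta=s-1$. Since $h\leq\ell$, these operators send $f$ to functions of norm at most $C\ell^{-1}(\ell+\omega)\|f\|_{1,\tau}$ and $C\omega^{-1}(\ell^{s-1}+\omega)\|f\|_{1,\tau}$. By \eqref{scales}, both quantities are $\lesssim T^{-1}\|f\|_{1,\tau}$.

Consider next an iterated commutator of $\cL_r$ with $|\alpha|$ position factors and $|\beta|$ frequency factors, where $|\alpha|+|\beta|\geq2$. Up to a unimodular constant, it equals
\[
h^{-1}(h/\ell)^{|\alpha|}(h/\omega)^{|\beta|}(\pa_\xi^\alpha\pa_x^\beta b_r)^w .
\]
We estimate its norm by (R1) and \eqref{moll}. It is $O(r^s/h)$ if $|\beta|\geq2$, $O(h/(\ell\omega))$ if $|\beta|=1$, and $O(h/\ell^2)$ if $\beta=0$. All three are $O(1/T)$, the first by \eqref{scales}.

The commutator $[\cL_r,Z_{i_1}\cdots Z_{i_k}]$ is a sum of iterated commutators of order $j\geq1$, each acting on a product of $k-j$ factors. Therefore
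\[
\|[\cL_r,Z_{i_1}\cdots Z_{i_k}]f\|\lesssim T^{-1}\|f\|_{k,\tau}.
\]
The energy inequality and Gronwall's lemma give \eqref{moments}. The norms involved stay finite because, for fixed $h$, $b_r^w$ is bounded with respect to them.

Now fix $y\in\R^d$ and a maximal $\omega$-separated set $\{\xi_k\}$ in $\supp\chi$. Write $\chi=\sum\chi_k$, where the functions $\chi_k(\xi_k+\omega\,\cdot)$ are bounded in $C_0^\infty(B(0,2))$. Let $(x_k(\tau),\xi_k(\tau))$ be the bicharacteristic through $(y,\xi_k)$ at time $t'$. Since $h/\omega\leq\ell$, the function $f_k=\chi_k(hD)\delta_y$ satisfies $\|f_k\|_{N,t'}\lesssim A_\omega$. We combine \eqref{moments} with the scaled Sobolev inequality
\[
\|v\|_{L^\infty}\lesssim A_\omega\sum_{|\alpha|\leq d}\big\|\big(\omega^{-1}(hD-\xi_k(t))\big)^\alpha v\big\|
\]
and obtain
\begin{equation}\label{tube}
|U_r(t,t')f_k(x)|\lesssim A_\omega^2\big(1+|x-x_k(t)|/\ell\big)^{-d-1}.
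\end{equation}

It remains to see that the points $x_k(t)$ are separated. Take $j\neq k$, and apply Lemma \ref{flow} to the corresponding bicharacteristics at the scale $\omega'=|\xi_j-\xi_k|\geq\omega$. It gives $|X|+|Y-Y(t')|\lesssim c\,\omega'$ between the times $t'$ and $t$. If $c$ is small, the frequencies remain in $B(0,4)$. Hence $\dot X=HY+O(|X|)$, where $H\geq c_0\,\mathrm{Id}$ is an average of $\pa_\xi^2b_r$. For small $c$ it follows that $\dot X\cdot Y(t')\geq c_0\omega'^2/2$, so that $|x_j(t)-x_k(t)|\geq c_0\ell/2$. Summing \eqref{tube} over $k$ proves the proposition.
\end{proof}

\section{Space-time estimates}

The object of this section is the following bound on the unregularized propagator.

\begin{thm}\label{model}
Let $\chi\in C_0^\infty(B(0,1))$ be real and let $2\leq q\leq\infty$ be nonexceptional. If $I$ is an interval with $|I|\leq1$ and $t'\in I$, then
\[
\|\chi(hD)U(\cdot,t')f\|_{L^q(I\times\R^d)}\lesssim h^{-\sigma_s(q)}\|f\| .
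\]
\end{thm}

We may assume that $I=[0,1]$, and we put $u(t)=U(t,t')f$ with $\|f\|=1$.

\subsection{The weak type estimate}
For an interval $I$ we write
\[
\|v\|_I=\sup_{t\in I}\|v(t)\|+\int_I\|\cL v(t)\|\dd t .
\]
Let $q_c=2+4/d$. For $q=q_s$ one checks that $q\sigma_s(q)=2/s$ and that
\begin{equation}\label{numer}
A_\omega^{q-2}h\omega^{-2}=h^{-2/s}T_\omega,\qquad(h^{d/2}A_\omega)^{q-q_c}=T_\omega,\qquad A_{\omega_0}^{q-2}=h^{-2/s}.
\end{equation}

\begin{prop}\label{weak}
Let $q=q_s$, let $\chi\in C_0^\infty(B(0,2))$ be real, and let $w$ be a probability measure on $\R^d$. Suppose that $|I|\leq1$ and $\|v\|_I\leq\nu$. For $A>0$, let $E$ be the subset of $I\times\R^d$ where $w*|\chi(hD)v(t)|>A$. Then
\[
h^{2/s}A^q|E|\lesssim\nu^q|I|+\nu^{q_c}(h^{d/2}A)^{q-q_c},
\]
and $E$ is empty unless $A\lesssim\nu h^{-d/2}$.
\end{prop}

\begin{proof}
By homogeneity we take $\nu=1$. Define $\omega$ by $A=C_0A_\omega$, where $C_0$ is a large constant. If $\omega>1$, then $E$ is empty by Bernstein's inequality. If $\omega<\omega_0$, Chebyshev's inequality gives $A^q|E|\lesssim A_{\omega_0}^{q-2}|I|=h^{-2/s}|I|$.

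Suppose that $\omega_0\leq\omega\leq1$ and put $r=h/\omega$. Split $I$ into $O(1+|I|/T_\omega)$ intervals $I'$ of length at most $cT_\omega$. By (R1), \eqref{moll} and \eqref{scales},
\begin{equation}\label{forcing}
\int_{I'}\|\cL_rv(t)\|\dd t\lesssim1+T_\omega r^s/h\lesssim1 .
\end{equation}
Let $F\subset I'\times\R^d$ have finite measure and let $|G|\leq1_F$. For any $t_1$,
\begin{align*}
\Big\|\int U_r(t_1,t)\chi(hD)G(t)\dd t\Big\|^2&=\iint\langle\chi(hD)U_r(t,t')\chi(hD)G(t'),G(t)\rangle\dd t\dd t'\\
&\lesssim h\omega^{-2}|F|+A_\omega^2|F|^2 .
\end{align*}
Here we used unitarity where $|t-t'|\leq h\omega^{-2}$, and Proposition \ref{kernel} elsewhere. The same bound applies to every truncation of $G$ in time. Duhamel's formula for $\cL_r$, together with \eqref{forcing}, therefore gives
\[
\int_F|\chi(hD)v|\lesssim(h\omega^{-2}|F|)^{1/2}+A_\omega|F| .
\]
The right-hand side is unchanged when $F$ is translated in $x$, so the inequality also holds for $w*|\chi(hD)v|$.

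Take $F=E\cap(I'\times\R^d)$, which has finite measure by Chebyshev's inequality. If $C_0$ is large, the last term is absorbed, and $A_\omega^2|F|\lesssim h\omega^{-2}$. By \eqref{numer} this means that $h^{2/s}A^q|F|\lesssim T_\omega$. Summing over $I'$ gives the bound $|I|+T_\omega$, which is the claim.
\end{proof}

In particular,
\[
|\{|\chi(hD)u|>A\}|\lesssim\min(A^{-2},h^{-2/s}A^{-q_s}),
\]
and this set is empty unless $A\lesssim h^{-d/2}$. We integrate against $A^{q-1}\dd A$. If $q_s<q<\infty$ we get $h^{n-qd/2}$. If $2<q<q_s$, we split the integral at $A_{\omega_0}=h^{-d/(2+s)}$ and get $A_{\omega_0}^{q-2}$. The cases $q=2,\infty$ are immediate. This proves Theorem \ref{model} for $q\neq q_s$.

\subsection{Reduction to transverse interactions}
For the rest of this section $q=q_s$. As $q$ is nonexceptional, either $s>1$ or $q>3$.

Let $\Lambda\geq100$ be a power of two, to be fixed in \eqref{transv}, and let $\omega$ run over dyadic numbers at most $1/\Lambda$. Let $\mathcal B$ be a bounded subset of $C_0^\infty(B(0,1))$, to be specified in the next proof. We define
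\begin{align*}
u_\omega^*(t,x,\xi)&=\sup_{m\in\mathcal B}\big|m\big((hD-\xi)/\omega\big)u(t,x)\big|,\\
u_\omega^\sharp(t,x)&=\sup_{\xi,\xi'}\min\big(u_\omega^*(t,x,\xi),u_\omega^*(t,x,\xi')\big).
\end{align*}
The second supremum is taken over
\begin{equation}\label{separated}
|\xi|,|\xi'|\leq1,\qquad\Lambda\omega\leq|\xi-\xi'|\leq8\Lambda\omega .
\end{equation}

\begin{lemma}\label{broad}
There is $C_1$ such that, for every dyadic $\omega'\leq1/\Lambda$,
\[
|\chi(hD)u|\leq C_1\Big(A_{\omega'}+\sum_{\omega'\leq\omega\leq1/\Lambda}u_\omega^\sharp\Big).
\]
\end{lemma}

\begin{proof}
Fix $(t,x)$, and choose $\psi\in C_0^\infty(B(0,2))$ with $0\leq\psi\leq1$ and $\psi=1$ on $B(0,1)$. Start from $m_{2/\Lambda}=\chi$. Given $m_{2\omega}$, choose $\xi_\omega\in\supp m_{2\omega}$ at which $u_\omega^*(t,x,\cdot)$ is at least half of its supremum on $\supp m_{2\omega}$, and set
\[
m_\omega=m_{2\omega}\,\psi\big((\cdot-\xi_\omega)/(\Lambda\omega)\big).
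\]
We stop if this vanishes identically. The support of $m_\omega$ has diameter at most $4\Lambda\omega$. Leibniz's rule and the summation of geometric series give $|\pa^\alpha m_\omega|\leq C_\alpha\omega^{-|\alpha|}$, whatever the points chosen.

Hence $m_{2\omega}-m_\omega$ is a sum of boundedly many functions $m((\cdot-\xi')/\omega)$, with $\xi'\in\supp(m_{2\omega}-m_\omega)$ and with $m$ in a fixed bounded set. We take this set as $\mathcal B$. Each couple $(\xi_\omega,\xi')$ satisfies \eqref{separated}, and $u_\omega^*(t,x,\xi')\leq2u_\omega^*(t,x,\xi_\omega)$. Thus
\[
|(m_{2\omega}-m_\omega)(hD)u(t,x)|\lesssim u_\omega^\sharp(t,x).
\]
We sum over $\omega\geq\omega'$ and use Bernstein's inequality $|m_{\omega'}(hD)u|\lesssim A_{\omega'}$.
\end{proof}

\begin{prop}\label{endpoint}
There are $\gamma_0\in(0,1/2]$ and $\eps>0$ such that, for $0<\gamma\leq\gamma_0$,
\[
\sum_{\omega:\ \hbar_\omega^d\leq\gamma}h^{2/s}(\gamma A_\omega)^q\,|\{u_\omega^\sharp>\gamma A_\omega\}|\lesssim\gamma^\eps .
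\]
\end{prop}

Let us check that this implies Theorem \ref{model}. We must bound
\[
\sum_{\omega'\text{ dyadic}}h^{2/s}A_{\omega'}^q\,|\{|\chi(hD)u|>2C_1A_{\omega'}\}| .
\]
Let $K$ be a large constant. The terms with $\omega'\leq K\omega_0$ have a bounded sum by Chebyshev's inequality and \eqref{numer}. So do those with $\omega'>1/\Lambda$, by Proposition \ref{weak}.

For the other terms, put $\gamma_k=\gamma_0(1+k)^{-2}2^{-kd/2}$. By Lemma \ref{broad}, at each point of the level set there is $k\geq0$ such that, with $\omega=2^k\omega'$,
\[
u_\omega^\sharp>\gamma_0(1+k)^{-2}A_{\omega'}=\gamma_kA_\omega .
\]
Moreover $\hbar_\omega^d\leq(2^kK)^{-2d}\leq\gamma_k$ if $K$ is large. These terms therefore contribute at most $C\sum_k(1+k)^{2q}\gamma_k^\eps$, which is finite.

We turn to the proof of Proposition \ref{endpoint}. We fix $\gamma$ and consider a scale $\omega$ with $\hbar_\omega^d\leq\gamma$. We drop the subscript from $T,\ell,A,\hbar$ and write
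\[
[E]=h^{2/s}(\gamma A)^q|E|,
\]
where $|E|$ is the outer measure.

\subsection{Localization along rays}
Let $\rho=\hbar^{1/2}\ell$. For $\hbar^{1/2}\leq\eta\leq1$, the class $S_\eta=S(\eta\ell,\omega)$ is contained in $S_*=S(\rho,\omega)$, whose semiclassical parameter is $\hbar^{1/2}$. For a symbol depending on time we put $\DD a=\pa_ta+\{b_\rho,a\}$.

\begin{lemma}\label{comm}
If $a(t)$ is bounded in $S_\eta$ and continuously differentiable in $t$, then on $L^2$
\[
[\cL,a^w]=(\DD a)^w+O\big(T^{-1}(\hbar^{(s-1)/2}+\hbar\eta^{-2})\big).
\]
The same holds on $L^2(\R^{2d})$ for the symbol $b(t,x,\xi)+b(t,x',\xi')$.
\end{lemma}

\begin{proof}
Let $r=h/\omega\leq\rho$. Replacing $b$ by $b_r$ costs $r^s/h=\hbar^{s-1}/T$. By (S3) in the class $S(r,\omega)$ and by \eqref{moll}, replacing $\frac ih[b_r^w,a^w]$ by $\{b_r,a\}^w$ costs
\[
h\big(r^{s-2}\omega^{-2}+(\eta\ell\omega)^{-1}+(\eta\ell)^{-2}\big)\lesssim T^{-1}(\hbar^{s-1}+\hbar\eta^{-2}).
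\]
Finally, $\pa_x(b_r-b_\rho)\in\rho^{s-1}S(r,\omega)$ and $\pa_\xi(b_r-b_\rho)\in\rho^sS(r,\omega)$. Hence $\{b_r-b_\rho,a\}^w$ has norm $O(\rho^{s-1}/\omega)=O(\hbar^{(s-1)/2}/T)$. The three steps apply unchanged in $\R^{2d}$.
\end{proof}

Suppose that the $a_i$ are bounded in $S_\eta$, that the $\eta T\,\DD a_i$ are bounded in $S_*$, and that their supports have bounded overlap. For $|I|\leq\eta T$ and $t\in I$ we then have
\begin{equation}\label{family}
\|a_i^wu\|_I\leq\|a_i^wu(t)\|+C\frac{|I|}{\eta T},\qquad\sum_i\|a_i^wu\|_I^2\lesssim1 .
\end{equation}
Indeed, $\|v\|_I\leq\|v(t)\|+2\int_I\|\cL v\|$ and $\cL a_i^wu=[\cL,a_i^w]u$. Lemma \ref{comm}, applied to finite sums $\sum\pm a_i$, gives $\sum_i\|[\cL,a_i^w]u\|^2\lesssim(\eta T)^{-2}$ at each time. Both inequalities follow, the second by (S1) and Minkowski's inequality.

We partition $[0,1]$ into intervals $J$ of length between $c_1T/2$ and $c_1T$, where $c_1$ is small depending on $\Lambda$. Fix a maximal $\omega$-separated subset of phase space. A \emph{ray} on $J$ is a bicharacteristic $p(t)=(x_p(t),\xi_p(t))$ of $b_\rho$ which lies in this subset at the initial time of $J$. By Lemma \ref{flow}, used in both time directions, the rays are $\omega/2$-separated at each $t\in J$, and every point is within $2\omega$ of one of them.

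Write $\phi\prec\tilde\phi$ if $\tilde\phi=1$ near $\supp\phi$. Fix smooth cutoffs $\phi_1\prec\phi_2\prec\phi_3$ with values in $[0,1]$. We require them to equal one on the $\dist$-ball of radius $5$ about the origin, and to be supported in that of radius $10$. Set
\[
a_p^{(i)}(t,x,\xi)=\phi_i\Big(\frac{x-x_p(t)}\ell,\frac{\xi-\xi_p(t)}\omega\Big),\qquad u_p^{(i)}=(a_p^{(i)})^wu,\qquad a_p=a_p^{(1)} .
\]
By \eqref{moll} and \eqref{scales}, within a distance $O(\omega)$ of $p(t)$ the functions
\begin{equation}\label{velocity}
\omega^{-1}(\pa_\xi b_\rho-\dot x_p)\quad\text{and}\quad T\omega^{-1}(\pa_xb_\rho+\dot\xi_p)
\end{equation}
obey the estimates of $S_*$. Consequently $T\,\DD a$ is bounded in $S_*$ for every cutoff $a$ of the above form, and \eqref{family} applies to such cutoffs with $\eta=1$.

The next lemma shows that a mass of size $\nu$ near a ray cannot appear or disappear too quickly.

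\begin{lemma}\label{leak}
There are $0<\theta<q-2$, $\kappa>0$ and $C_2$ with the following property. If $\hbar^\kappa\leq\nu\leq1$, if $I\subset J$ has length at most $\nu^\theta T$, and if $t\in I$, then
\[
\|u_p^{(i)}\|_I\leq C_2\big(\|u_p^{(i+1)}(t)\|+\nu\big),\qquad i=1,2 .
\]
\end{lemma}

\begin{proof}
Insert cutoffs $a_p^{(i)}=a_0\prec a_1\prec\dots\prec a_N=a_p^{(i+1)}$ of the same form. For $j<N$, (S2) gives
\[
(T\DD a_j)^w(1-a_{j+1}^w)=O(\hbar^{1/2}),\qquad a_j^w(1-a_N^w)=O(\hbar).
\]
By Lemma \ref{comm} we deduce that
\[
\|a_j^wu\|_I\lesssim\|a_N^wu(t)\|+\hbar+\nu^\theta\big(\|a_{j+1}^wu\|_I+\hbar^{(s-1)/2}\big).
\]
Since $\|a_N^wu\|_I\lesssim1$, iteration yields
\[
\|a_0^wu\|_I\lesssim\|a_N^wu(t)\|+\hbar+\nu^\theta\hbar^{(s-1)/2}+\nu^{N\theta}.
\]
If $s>1$, take $N>1/(q-2)$, $\theta=1/N$ and $\kappa=(s-1)/2$. If $s=1$, take $N=\theta=\kappa=1$, which is allowed because $q>3$.
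\end{proof}

We also need a microlocal form of Proposition \ref{weak}.

\begin{lemma}\label{local}
Let $I\subset J$, let $a(t)$ be real and bounded in $S_\eta$, and put $\nu=\|a^wu\|_I$. Let $E\subset I\times\R^d$. Suppose that for each $(t,x)\in E$ there is $|\xi|\leq1$ such that $u_\omega^*(t,x,\xi)>\gamma A$ and $a(t)=1$ on $B(x,\eta\ell)\times B(\xi,2\omega)$. If $\gamma_0$ is small enough, then
\[
[E]\lesssim\nu^q|I|+\nu^{q_c}\gamma^{q-q_c}T\qquad\text{and}\qquad[E]\lesssim\nu^qT .
\]
\end{lemma}

\begin{proof}
For $m\in\mathcal B$, write $m((hD-\xi)/\omega)v(x)=\langle v,k\rangle$. Then $\|k\|\lesssim A$, and $k$ has its semiclassical frequencies in $B(\xi,\omega)$. It decays rapidly away from $x$ at the scale $h/\omega\leq\hbar^{1/2}\eta\ell$. Thus $k$ is microlocalized, up to any power of $\hbar$, where $a=1$, and the calculus in $S_\eta$ gives
\[
\|(1-a^w)k\|\lesssim\hbar^{d+1}A\leq\gamma_0^{1/d}\gamma A .
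\]
Hence at each point of $E$ we have $|m((hD-\xi)/\omega)a^wu(t,x)|>\gamma A/2$ for some $m\in\mathcal B$. By Cauchy--Schwarz, $E$ is empty unless $\gamma\lesssim\nu$.

Let $\tilde\chi\in C_0^\infty(B(0,2))$ be real and equal to one on $B(0,3/2)$. Let $w$ be the probability density proportional to $(1+\omega|x|/h)^{-d-1}$. Then $w*|\tilde\chi(hD)a^wu|\gtrsim\gamma A$ on $E$. The first bound follows from Proposition \ref{weak} and \eqref{numer}. The second follows from the first, since $\gamma\lesssim\nu$.
\end{proof}

\subsection{Transverse pairs}
Given two rays $p,p'$ on $J$, let $E_{p,p'}$ be the set of $(t,x)\in J\times\R^d$ for which there are $\xi,\xi'$ satisfying \eqref{separated} and
\begin{gather*}
u_\omega^*(t,x,\xi)>\gamma A,\qquad u_\omega^*(t,x,\xi')>\gamma A,\\
\dist(p(t),(x,\xi))\leq2\omega,\qquad\dist(p'(t),(x,\xi'))\leq2\omega .
\end{gather*}
These sets cover $\{u_\omega^\sharp>\gamma A\}$. We call $(p,p')$ a \emph{pair} if $E_{p,p'}$ is nonempty.

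Consider a pair, and let $\xi,\xi'$ be associated with one point of $E_{p,p'}$. Apply Lemma \ref{flow} at the scale $9\Lambda\omega$. If $c_1$ is small, then throughout $J$
\[
|x_p-x_{p'}|\leq9\ell,\qquad|\xi_p-\xi_{p'}-(\xi-\xi')|\leq5\omega,\qquad|\xi_p|,|\xi_{p'}|\leq2 .
\]
Thus $(\Lambda-5)\omega\leq\dist(p,p')\leq9\Lambda\omega$, and each ray belongs to boundedly many pairs.

Let $e=(\xi-\xi')/|\xi-\xi'|$. For $(y,\zeta)\in\supp a_p(t)$ and $(y',\zeta')\in\supp a_{p'}(t)$, the convexity assumption \eqref{convex} gives
\begin{equation}\label{transv}
e\cdot\big(\pa_\xi b_\rho(t,y,\zeta)-\pa_\xi b_\rho(t,y',\zeta')\big)\geq(c_0\Lambda-C)\omega\geq\omega .
\end{equation}
Here $C$ does not depend on $\Lambda$, and we now fix $\Lambda$ so that the last inequality holds.

\begin{lemma}\label{morawetz}
There is $\eps_1>0$ such that $[E_{p,p'}]\lesssim\gamma^{\eps_1}T$ for every pair.
\end{lemma}

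\begin{proof}
Let $\eta=\gamma^{\eps_2}$ with $\eps_2=\frac12\min(1/d,q-q_c)$. Then $\eta\geq\hbar^{1/2}$ and $\eta^2\geq\gamma^{q-q_c}$. Choose $\psi\in C_0^\infty((-3,3))$ with $0\leq\psi\leq1$ and $\psi=1$ on $[-2,2]$. For integers $j$ set
\[
\psi_j=\psi\Big(\frac{e\cdot(x-x_p(t))}{\eta\ell}-j\Big),\qquad a_j=a_p\psi_j,\qquad a_j'=a_{p'}\psi_j .
\]
By \eqref{velocity}, both families satisfy the hypotheses of \eqref{family}. Put
\[
H(t)=\sup_j\min\big(\|a_j^wu(t)\|,\|(a_j')^wu(t)\|\big).
\]

Split $J$ into intervals $I$ of length $\simeq\eta^2T$, and let $\nu_j$ be the smaller of $\|a_j^wu\|_I$ and $\|(a_j')^wu\|_I$. By \eqref{family}, we have $\sum\nu_j^2\lesssim1$, and $\nu_j\lesssim H(t)+\eta$ for every $t\in I$. Lemma \ref{local} applies, with either $a_j$ or $a_j'$, to the part of $E_{p,p'}$ where $|e\cdot(x-x_p(t))/(\eta\ell)-j|\leq1$. Hence
\begin{equation}\label{strips}
[E_{p,p'}\cap(I\times\R^d)]\lesssim|I|\sum_j\nu_j^{2+4/d}\lesssim\int_I(H(t)+\eta)^{4/d}\dd t .
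\end{equation}

To estimate $H$, consider $W(t,x,x')=u(t,x)u(t,x')$. It solves the equation with symbol $b(t,x,\xi)+b(t,x',\xi')$. Let $F$ be smooth and nondecreasing, with $F'$ compactly supported and $F'\geq1$ on $[-6,6]$. Set
\[
\mathfrak a=a_p(t,x,\xi)^2\,a_{p'}(t,x',\xi')^2\,F\Big(\frac{e\cdot(x-x')}{\eta\ell}\Big).
\]
Then $\mathfrak a$ is bounded in $S_\eta$, and $\eta T\DD\mathfrak a$ is bounded in $S_*$. The terms of $\eta T\DD\mathfrak a$ in which $\DD$ falls on $a_p$ or $a_{p'}$ are $O(\eta)$. The remaining term is at least $a_p^2a_{p'}^2F'$, by \eqref{transv}. Therefore, for every $j$,
\[
\eta T\DD\mathfrak a\geq a_j(t,x,\xi)^2a_j'(t,x',\xi')^2-C\eta .
\]
We apply (S4) and (S2) in $S_*$, with errors $O(\hbar^{1/2})=O(\eta)$, and then Lemma \ref{comm}. Taking the supremum over $j$, we get
\[
H(t)^4\leq\eta T\frac{\mathrm d}{\mathrm dt}\langle\mathfrak a^wW,W\rangle+C\eta .
\]
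Since $\mathfrak a^w$ is bounded, $\int_JH^4\dd t\lesssim\eta T$. Summing \eqref{strips} over $I$ and using H\"older's inequality, we find $[E_{p,p'}]\lesssim\eta^{1/d}T$.
\end{proof}

The last ingredient is a count of pairs over all scales at once.

\begin{lemma}\label{count}
Fix $t$ and $\nu>0$. The number of pairs, at all the scales $\omega$ under consideration, such that $\|u_p^{(3)}(t)\|\geq\nu$ and $\|u_{p'}^{(3)}(t)\|\geq\nu$ is $O(\nu^{-2})$.
\end{lemma}

\begin{proof}
Take a finite collection of such pairs. A pair at scale $\omega$ determines two balls of radius $10\omega$, which contain the supports of its symbols $a^{(3)}(t)$. They are more than $\omega$ apart, and their union has diameter at most $10\Lambda\omega$.

The metric is doubling and the rays are separated. We can therefore keep a fixed proportion of the collection, say $N$ pairs, with two properties: distinct scales differ by a factor of at least $100\Lambda$, and the balls of distinct pairs at the same scale $\omega$ are at least $100\Lambda\omega$ apart.

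Go through these pairs in order of decreasing scale. We maintain a family of balls in which any two, of scales $\omega$ and $\omega'$, are at least $\min(\omega,\omega')$ apart. When we reach a pair at scale $\omega$, we add its two balls and discard the earlier balls lying within $\omega$ of them. A discarded ball has scale at least $100\Lambda\omega$. Two such balls would be within $(10\Lambda+2)\omega$ of each other, which is impossible. Thus each step increases the size of the family, and we end with at least $N$ disjoint balls.

The corresponding symbols $a^{(3)}$ have disjoint supports and are bounded in $S(\ell_{\omega_0},\omega_0)$, where $\ell_{\omega_0}\omega_0=h$. By (S1), $N\nu^2\lesssim1$.
\end{proof}

\subsection{Summation}
We now prove Proposition \ref{endpoint}. Choose $C_3\geq4C_2$ so that $\|u_p^{(2)}(t)\|\leq C_3$ for all $p$ and $t$. Let $\nu_0=\nu_0(\omega)$ be the least dyadic number which is at least $\hbar^\kappa$. For each dyadic $\nu\in[\nu_0,1]$, split every $J$ into intervals $I$ with $|I|\leq\nu^\theta T$ and $|I|\simeq\nu^\theta T$.

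Given such an interval and a pair, we say that the triple $(I,p,p')$ has \emph{type} $\nu$ if, for some $t\in I$, $\nu$ is the least dyadic number in $[\nu_0,1]$ such that
\[
\min\big(\|u_p^{(2)}(t)\|,\|u_{p'}^{(2)}(t)\|\big)\leq C_3\nu .
\]
The sets $E=E_{p,p'}\cap(I\times\R^d)$ attached to the triples of all types cover $\{u_\omega^\sharp>\gamma A\}$. For a triple of type $\nu$, Lemmas \ref{local} and \ref{leak} give
\begin{equation}\label{triple}
[E]\lesssim T\min\big(\|u_p^{(1)}\|_I,\|u_{p'}^{(1)}\|_I\big)^q,\qquad\min\big(\|u_p^{(1)}\|_I,\|u_{p'}^{(1)}\|_I\big)\lesssim\nu .
\end{equation}

Consider first the type $\nu_0$. There are $O((\nu_0^\theta T)^{-1})$ intervals $I$. By \eqref{triple} and \eqref{family}, each contributes $O(T\nu_0^{q-2})$. Since $\hbar_\omega\leq\gamma^{1/d}$ varies geometrically with $\omega$, the total over all scales is at most
\[
C\sum_\omega\hbar_\omega^{\kappa(q-2-\theta)}\lesssim\gamma^{\kappa(q-2-\theta)/d}.
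\]

Now let $(I,p,p')$ have type $\nu>\nu_0$. At some time in $I$, both $u_p^{(2)}$ and $u_{p'}^{(2)}$ have norm greater than $2C_2\nu$. Lemma \ref{leak} with $i=2$ then shows that $u_p^{(3)}$ and $u_{p'}^{(3)}$ have norm at least $\nu$ at \emph{every} time in $I$. Let $N_\omega(\nu)$ be the number of these triples at scale $\omega$, with $N_\omega(\nu)=0$ if $\nu\leq\nu_0(\omega)$. Integrating Lemma \ref{count} over $[0,1]$, we obtain
\[
\sum_\omega\nu^\theta T_\omega N_\omega(\nu)\lesssim\nu^{-2}.
\]
By \eqref{triple} and Lemma \ref{morawetz}, each triple contributes at most $CT_\omega\min(\nu^q,\gamma^{\eps_1})$. The total is therefore bounded by a constant times
\[
\sum_{\nu\text{ dyadic}}\nu^{-2-\theta}\min(\nu^q,\gamma^{\eps_1})\lesssim\gamma^{\eps_1(q-2-\theta)/q}.
\]
As $\theta<q-2$, this proves Proposition \ref{endpoint}, and with it Theorem \ref{model}.

\section{Resolvent estimates}

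We pass from Theorem \ref{model} to Theorem \ref{T2}. The scheme follows \cite{KT,KTZ} and \cite{Cu}, where cluster bounds for Lipschitz metrics are converted into resolvent bounds. We give the details for completeness. In this section $2<q<\infty$ is nonexceptional and $\sigma=\sigma_s(q)$.

\subsection{Inhomogeneous estimates}
The lemma of Christ and Kiselev \cite{CK} states the following. If an integral operator in time, with continuous operator-valued kernel, is bounded from $L^p$ to $L^q$ and $p<q$, then its restriction to $t'<t$ is bounded too, with a norm larger by at most a factor $C_{p,q}$.

Let $\chi$ be as in Theorem \ref{model}. By that theorem and its dual, the kernel $\chi(hD_x)U(t,t')\chi(hD_x)$ defines an operator from $L^{q'}$ to $L^q$ of norm $O(h^{-2\sigma})$ on any interval of length at most one. The same is then true of its retarded and advanced parts.

Suppose that $v=\chi(hD_x)v\in L^2(\R^n)$ and $\cL v=F_1+\chi(hD_x)F_2$. We claim that for every $\mu\geq1$
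\begin{equation}\label{inhom}
\|v\|_{L^q}\lesssim h^{-\sigma}\big(\mu^{1/2}\|v\|+\mu^{-1/2}\|F_1\|\big)+h^{-2\sigma}\|F_2\|_{L^{q'}},
\end{equation}
with all norms taken over $\R^n$. In an interval $I$ of length $1/\mu$, choose $t_1$ such that $\|v(t_1)\|^2\leq\mu\|v\|_{L^2(I\times\R^d)}^2$. Duhamel's formula from $t_1$, Theorem \ref{model} and the preceding remark give \eqref{inhom} on $I\times\R^d$. We then sum over the intervals in $\ell^q$, which is possible because $q'<2<q$.

For small $h$, the radii $4$ in \eqref{convex} and $1$ in Theorem \ref{model} may be replaced by $1/2$ and $1/8$. It suffices to change $h$ into $8h$ and $b(t,x,\xi)$ into $8b(t,x,\xi/8)$.

\subsection{Quasimode estimates}
On $M$ we write $\|u\|_{H^1_h}=\|u\|+\|h\nabla u\|$.

\begin{prop}\label{quasi}
Let $g$ be of class $C^s$, $1\leq s<2$, and assume that $n(1/2-1/q)\leq2$. Let $u\in H^1(M)\cap L^q(M)$ satisfy $(-h^2\Delta_g-1)u=f_1+f_2$, where $f_2=0$ if $n(1-2/q)>2$. For small $h$ and $1\leq\mu\leq1/h$,
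\[
\|u\|_{L^q}\lesssim h^{-\sigma}\big(\mu^{1/2}\|u\|_{H^1_h}+\mu^{-1/2}h^{-1}\|f_1\|\big)+h^{-2\sigma-1}\|f_2\|_{L^{q'}}.
\]
\end{prop}

\begin{proof}
Multiply $u,f_1,f_2$ by an element of a fine partition of unity, and call the results $\tilde u,\tilde f_1,\tilde f_2$. We may choose coordinates $y$ and extend $g$ to a $C^s$ metric on $\R^n$ so that $|g^{jk}-\delta^{jk}|\leq\eps$, with $\eps$ as small as we wish. Since $g$ is Lipschitz,
\[
P\tilde u:=(hD_jg^{jk}hD_k-1)\tilde u=\tilde f_1+\tilde f_2+hf_3,\qquad\|f_3\|\lesssim\|u\|_{H^1_h}.
\]
Repeated indices are summed.

Let $\Gamma(\zeta)$ be a cutoff equal to one near $|\zeta|=1$ and supported in $||\zeta|-1|\leq1/10$. Put $Q=(1-\Gamma(hD))(|hD|^2-1)^{-1}$ and $\tilde g^{jk}=g^{jk}-\delta^{jk}$. Then
\[
(1-\Gamma(hD))\tilde u=QP\tilde u-QhD_jhD_k(\tilde g^{jk}\tilde u)+QhD_j\big((hD_k\tilde g^{jk})\tilde u\big).
\]
By Mikhlin's theorem, the last two terms have $L^q$ norm at most $(C\eps+C_\eps h)\|\tilde u\|_{L^q}$, and they can be absorbed. By Sobolev's inequality, $Q$ maps $L^2$ to $L^q$ with norm $O(h^{-\sigma-1/2})$. When $n(1-2/q)\leq2$, it maps $L^{q'}$ to $L^q$ with norm $O(h^{-2\sigma-1})$. Since $\mu\leq1/h$, the term $QP\tilde u$ obeys the required bound.

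It remains to estimate $\Gamma(hD)\tilde u$. Write $\Gamma$ as a finite sum of cutoffs $\Gamma_i$. After a rotation we may assume that $y=(t,x)$, $\zeta=(\tau,\xi)$, and that $\Gamma_i$ is supported in $\{\tau>1/2,\ |\xi|<1/16\}$. For $|\xi|\leq3/4$ we factor
\[
g^{jk}\zeta_j\zeta_k-1=g^{11}(\tau-\tau_+)(\tau-\tau_-).
\]
The roots $\tau_\pm(y,\xi)$ are smooth functions of $(g^{jk}(y),\xi)$, close to $\pm\sqrt{1-|\xi|^2}$ with their $\xi$-derivatives. Let $b$ be $-\tau_+$ multiplied by a cutoff which equals one for $|\xi|\leq1/2$ and is supported in $|\xi|<3/4$. If $\eps$ is small, $b$ satisfies the assumptions of Section 3, with radius $1/2$ in \eqref{convex}.

Put $v=\Gamma_i(hD)\tilde u$ and $k=\Gamma_i/(g^{11}(\tau-\tau_-))$. By (R2), applied in $\R^n$,
\[
k(y,hD)P\tilde u=(hD_t+b(y,hD_x))v+O_{L^2}(h\|u\|_{H^1_h}).
\]
Let $\tilde\Gamma\in C_0^\infty(\{|\xi|<1/10\})$ equal one on $\supp\Gamma_i$, and set $K=\tilde\Gamma(hD)k(y,hD)$. The commutator $[\tilde\Gamma(hD),b(y,hD_x)]$ is $O(h)$ on $L^2$, as one sees by writing $\tilde\Gamma(hD)$ as a superposition of translations. So is $b(y,hD_x)-b^w$, by (R2). Hence
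\[
\cL v=ih^{-1}K(\tilde f_1+\tilde f_2)+O_{L^2}(\|u\|_{H^1_h}).
\]
Take a real $\chi\in C_0^\infty(B(0,1/8))$ equal to one on $B(0,1/10)$. Then $v=\chi(hD_x)v$ and $K=\chi(hD_x)K$. By (R1), $K$ is bounded on $L^2$ and on $L^{q'}$. The required bound for $v$ is now \eqref{inhom}.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
We use Smith's estimate \cite{Sm2}: for Lipschitz metrics,
\[
\|\Pi_\lambda\|_{L^2\to L^\infty}\lesssim\lambda^{(n-1)/2},\qquad\lambda\geq1 .
\]
It gives \eqref{cluster} for $q=\infty$ and for bounded $\lambda$, while the case $q=2$ is trivial.

Let $\lambda$ be large, $u=\Pi_\lambda u$ and $h=1/\lambda$. Then $\|u\|_{H^1_h}\lesssim\|u\|$ and $\|(h^2\Delta_g+1)u\|\lesssim h\|u\|$. Proposition \ref{quasi} with $\mu=1$ gives \eqref{cluster} when $n(1/2-1/q)\leq2$. Any remaining finite $q$ lies between $2n/(n-4)$ and $\infty$. Since $2n/(n-4)>q_s$, it is covered by interpolation.

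For \eqref{resolvent}, let $f\in L^2(M)$ and $u=R(z)f$, so that $u\in H^1\subset L^q$. Multiply the identity $\|\nabla u\|^2+z\|u\|^2=\langle f,u\rangle$ by $\overline{\sqrt z}$ and take real parts. This gives
\begin{equation}\label{energy}
\re\sqrt z\,\big(\|\nabla u\|^2+|z|\|u\|^2\big)\leq|z|^{1/2}\|f\|_{L^{q'}}\|u\|_{L^q}.
\end{equation}
For bounded $z\in\Xi_\delta$, \eqref{resolvent} follows from \eqref{energy} and Sobolev's inequality.

For large $z$, take $h=|z|^{-1/2}$ and $\mu=\max(1,\re\sqrt z)\simeq\re\sqrt z$. Then \eqref{energy} gives $\mu\|u\|_{H^1_h}^2\lesssim h\|f\|_{L^{q'}}\|u\|_{L^q}$. Moreover,
\[
(-h^2\Delta_g-1)u=-h^2(z+|z|)u+h^2f,\qquad h^2|z+|z||\leq2h\mu .
\]
Proposition \ref{quasi} yields
\[
\|u\|_{L^q}\lesssim h^{\frac12-\sigma}\|f\|_{L^{q'}}^{1/2}\|u\|_{L^q}^{1/2}+h^{1-2\sigma}\|f\|_{L^{q'}}.
\]
Thus $\|u\|_{L^q}\lesssim h^{1-2\sigma}\|f\|_{L^{q'}}$, which is \eqref{resolvent}. Theorem \ref{T2} and Theorem \ref{T1}(i) are proved.

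\section{Counterexamples}

We finish with the proof of Theorem \ref{T1}(ii). Both constructions are local. The first is that of Smith and Sogge \cite{SS}. The second adapts to the Laplace--Beltrami operator the exponentially localized modes of \cite{CZ,KST1}.

Let $q=2n/(n-2)$ and suppose that \eqref{main} holds in $\Xi_\delta$. The inequality \eqref{energy} is valid for any continuous metric, and it gives $\|R(z)\|_{L^{q'}\to L^2}\lesssim|z|^{-1/4}$. By duality, $\|R(z)\|_{L^2\to L^q}\lesssim|z|^{-1/4}$. Taking $z=(\delta+i\lambda)^2$ with $\lambda\geq1$, we obtain
\begin{equation}\label{necessary}
\|u\|_{L^q}\lesssim\lambda^{1/2}\|u\|+\lambda^{-1/2}\|(\Delta_g+\lambda^2)u\| .
\end{equation}
We shall contradict this inequality.

\subsection{The case $1\leq s<2-4/n$}
Near the origin of a chart with coordinates $(t,x)\in\R\times\R^{n-1}$, let $g=(1-|x|^s)(\mathrm dt^2+\mathrm dx^2)$, and extend it to a $C^s$ metric on $M$. Up to first order terms with bounded coefficients,
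\[
\Delta_g+\lambda^2=(1-|x|^s)^{-1}(\pa_t^2+\Delta_x+\lambda^2-\lambda^2|x|^s).
\]
Let $w$ be the ground state of $-\Delta_x+|x|^s$, with eigenvalue $E_0$. Both $w$ and $\nabla w$ decay rapidly. Put $r=\lambda^{-2/(2+s)}$, $\tau=(\lambda^2-E_0r^{-2})^{1/2}$ and
\[
u=\phi(t,x)e^{i\tau t}w(x/r),
\]
where $\phi$ is a fixed cutoff equal to one near the origin. Without $\phi$, this function is annihilated by the operator in parentheses. Hence $\|(\Delta_g+\lambda^2)u\|\lesssim\lambda\|u\|$. On the other hand,
\[
\|u\|_{L^q}/\|u\|\simeq r^{-(n-1)/n}=\lambda^{\frac{2(n-1)}{n(2+s)}}.
\]
The exponent exceeds $1/2$ exactly when $s<2-4/n$, so \eqref{necessary} fails.

\subsection{The case $0<s<1$}
Let $\lambda$ be large and $R=\lambda^{-(1-s)/2}$. In polar coordinates $(r,\vartheta)$ on $B(0,4R)\subset\R^n$, consider
\[
g=a(r)^2\,\mathrm dr^2+a(r)^{2/(n-1)}r^2\,\mathrm d\vartheta^2 .
\]
On radial functions, $\Delta_g=a^{-2}\Delta$.

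Let $\Phi$ be the smooth radial solution of $\Delta\Phi+\Phi=0$ with $\Phi(0)=1$, and put $j(t)=t^{(n-1)/2}\Phi(t)$. By the asymptotics of Bessel functions, $j$, $j'$ and $j''$ are bounded for $t\geq1$, and $j$ is asymptotic to a nonzero sinusoid. Take $0\leq\psi\in C_0^\infty((1,2))$, not identically zero, and set
\begin{gather*}
\beta(r)=\lambda^{-s}\psi(r/R),\qquad a^2=1+4\beta jj'+\lambda^{-1}\beta'j^2-\beta^2j^4,\\
u_0(r)=\Phi(\lambda r)\exp\Big(-\lambda\int_0^r\beta(r')j(\lambda r')^2\dd r'\Big).
\end{gather*}
In the formula for $a^2$, the functions $j$ and $j'$ are evaluated at $\lambda r$. Differentiating $r^{(n-1)/2}u_0$ twice shows that $\Delta u_0+\lambda^2a^2u_0=0$, that is, $(\Delta_g+\lambda^2)u_0=0$.

The metric is smooth, and it is Euclidean outside the shell $R<r<2R$. It differs from the Euclidean metric by $O(\lambda^{-s})$, with gradient $O(\lambda^{1-s})$. It is therefore bounded in $C^s$ uniformly in $\lambda$.

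For $r\geq2R$, the exponential factor in $u_0$ is at most $\exp(-c\lambda^{(1-s)/2})$. Multiply $u_0$ by a cutoff at the scale $R$, equal to one on $B(0,2R)$ and supported in $B(0,4R)$. The resulting smooth function $u$ satisfies, for every $N$,
\[
\|(\Delta_g+\lambda^2)u\|\lesssim\lambda^{-N},\qquad\|u\|\lesssim\lambda^{(1-n)/2}R^{1/2},\qquad\|u\|_{L^q}\gtrsim\lambda^{1-n/2}.
\]
The last bound comes from the ball $r\leq1/\lambda$.

Now choose $\lambda_k\to\infty$ so fast that balls of radii $4R_k$ can be placed disjointly in a chart of $M$ on which a smooth background metric is Euclidean. Making the above modification in each ball produces a single $C^s$ metric on $M$. For this metric, \eqref{necessary} would imply $1\lesssim R_k^{1/2}$, although $R_k\to0$. This contradiction completes the proof of Theorem \ref{T1}.

\end{document}
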